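\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bphi}{\bm{\varphi}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dy}{\,\mathrm{d}y}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}

\title{On the motion of point defects in a planar flow\\ of a nematic liquid crystal}
\author{Claude}
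\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Ginzburg--Landau model of a nematic flow in a bounded planar domain, with a director field that carries $N$ point defects of core size $\ep$. As $\ep\to0$, a subsequence of solutions converges to a weak solution of the Ericksen--Leslie system with point singularities, and the defects are carried by the fluid. Their trajectories $h_i$ belong to $W^{1,2}$ and satisfy
\[
h_i'(t)=\bu(t,h_i(t))\quad\mbox{for a.a. } t,
\]
where $h_i(t)$ is a Lebesgue point of the velocity $\bu(t,\cdot)$. The equations are not regularized, and the data may have any bounded energy in excess of that of the cores. The result is global in time if all defects have the same sign.
\end{abstract}

\section{Introduction}

A widely used model of a flowing nematic, introduced by Lin and Liu \cite{LL95}, couples the Navier--Stokes system to a transported Ginzburg--Landau equation with a small parameter $\ep$. In the plane, the limit $\ep\to0$ is well understood as long as the energy stays bounded. It leads to the simplified Ericksen--Leslie system, see Hong \cite{Ho}, Kortum \cite{Ko}, and Du, Huang and Wang \cite{DHW}, as well as the existence theory of Lin, Lin and Wang \cite{LLW}. A point defect of a planar director costs the energy $\pi|\log\ep|$, so these results do not describe the motion of defects.

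Without the fluid, Lin \cite{Li} and Jerrard and Soner \cite{JS98} showed that defects stay at rest on bounded time intervals and move only on the time scale $|\log\ep|$. With the fluid, they are expected to follow the flow that their own elastic stress generates. We refer to the survey \cite{LL01} for the background, and to \cite{KLM,TDY} for formal and numerical studies of this backflow. The closest rigorous result known to us is due to Gan, Hu and Lin \cite{GHL}. They proved a transport law for a modified system, in which the transport velocity is replaced by a nonlocal average.

As far as we know, the problem has remained open for the original system. There are two obstacles. The elastic stress is unbounded in $L^1$, and its limit is not integrable at the defects. Moreover, the energy controls the velocity only in $W^{1,2}$, where point values have no meaning.

We solve this problem in the following setting:
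\begin{itemize}
\item The system is the one of \cite{LL95}. A corotational coupling may be added, which covers the planar corotational Beris--Edwards model.
\item There are $N$ defects of degree $\pm1$ and the initial energy is at most $\pi N|\log\ep|+C$. The constant $C$ is arbitrary.
\item The result holds as long as the defects stay apart from each other and from the boundary. This is the case for all times if their degrees agree.
\end{itemize}

The main idea is borrowed from the work of Feireisl, Roy and Zarnescu \cite{FRZ} on small rigid bodies. They make a solenoidal test function \emph{constant}, rather than zero, near each moving body, and they estimate the speed of the body by the dissipation. We treat the cores of the defects as such bodies. A test function that is constant near a core does not see the singular stress, yet it still measures the force exerted on the fluid. For rigid balls that follow the flow see also \cite{BFRZ}. A different way of cancelling concentrations in the elastic stress, at bounded energy, is used in \cite{Ko,DHW}.

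The new step is to use such test functions on all dyadic scales $r$ around a defect at once. On each scale, the momentum equation and the director equation give two relations between the speed of the defect, the mean velocity of the fluid, and the elastic force. The errors are square summable over the scales. The scale $r$ then controls the trajectory at the time frequency $r^{-2}$, which yields both its $W^{1,2}$ regularity and the law of motion.

Section \ref{m} contains the formulation of the problem and the main theorem. In Section \ref{u}, we locate the defects and obtain bounds independent of $\ep$. The test functions are constructed in Section \ref{r}, and the proof is completed in Section \ref{c}.

\section{Problem formulation, main result}\label{m}

Let $\Omega\subset\R^2$ be a smooth, bounded, simply connected domain. We identify $\R^2$ with $\mathbb{C}$ and write $x^\perp=(-x_2,x_1)$, $a\times b=a^\perp\cdot b$, $\nabla^\perp=(-\partial_2,\partial_1)$, $\curl=\nabla^\perp\cdot{}$. The velocity $\bu$ and the director $d$, both with values in $\R^2$, satisfy
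\begin{align}
\Div\bu&=0,\label{m1}\\
\partial_t\bu+\Div(\bu\otimes\bu)+\nabla\Pi&=\Delta\bu-\Div(\nabla d\odot\nabla d)-\kappa\nabla^\perp(d\times f),\label{m2}\\
\partial_td+\bu\cdot\nabla d-\ii\kappa(\curl\bu)\,d&=f,\qquad f=\Delta d+\ep^{-2}(1-|d|^2)d,\label{m3}
\end{align}
with $\bu=0$ and $d=g$ on $\partial\Omega$. Here $(\nabla d\odot\nabla d)_{kl}=\partial_kd\cdot\partial_ld$, the map $g:\partial\Omega\to\mathbb{S}^1$ is smooth, and $\kappa\in\R$ is fixed.

The system of \cite{LL95} corresponds to $\kappa=0$. For $\kappa=1$ and $d=Q_{11}+\ii Q_{12}$ we get, up to normalization, the planar corotational $Q$-tensor model, cf.\ \cite{PZ}. The material constants are set to one, as their values play no role below.

\subsection{Weak formulation}\label{ws}

For $A\subset\Omega$ put
\[
E_\ep(d;A)=\int_A\Big[\frac12|\nabla d|^2+\frac{(1-|d|^2)^2}{4\ep^2}\Big]\dx,\qquad E_\ep(d)=E_\ep(d;\Omega).
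\]
We consider any solution with the following properties. For $\kappa=0$, their existence goes back to \cite{LL95}.

\subsubsection{Regularity}
For every $T>0$,
\[
\bu\in C_{\rm weak}([0,T];L^2)\cap L^2(0,T;W^{1,2}_0),\qquad d\in C([0,T];W^{1,2})\cap L^2(0,T;W^{2,2}).
\]
Moreover, $|d|\le1$, $d=g$ on $\partial\Omega$, $d(0)=d_0$, and \eqref{m1}, \eqref{m3} hold a.e.

\subsubsection{Momentum balance}
For all solenoidal $\bphi\in C_c^\infty([0,\infty)\times\Omega;\R^2)$,
\begin{multline}\label{m4}
\int_0^\infty\!\!\int_\Omega\Big[\bu\cdot\partial_t\bphi+(\bu\otimes\bu-\nabla\bu+\nabla d\odot\nabla d):\nabla\bphi+\kappa(d\times f)\curl\bphi\Big]\dx\dt\\
=-\int_\Omega\bu_0\cdot\bphi(0)\dx.
\end{multline}

\subsubsection{Total energy dissipation}
For all $\tau\ge0$,
\begin{equation}\label{m5}
\frac12\|\bu(\tau)\|_{L^2}^2+E_\ep(d(\tau))+\int_0^\tau\big(\|\nabla\bu\|_{L^2}^2+\|f\|_{L^2}^2\big)\dt\le\frac12\|\bu_0\|_{L^2}^2+E_\ep(d_0).
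\end{equation}

\subsection{Defects}

Defects are detected by the Jacobian $Jd=\det\nabla d=\frac12\curl(d\times\nabla d)$, measured in the flat norm
\[
\|\sigma\|_\flat=\sup\big\{\langle\sigma,\chi\rangle\ \big|\ \chi\in W^{1,\infty}(\Omega),\ \chi|_{\partial\Omega}=0,\ |\nabla\chi|\le1\big\}.
\]
Fix $q_1,\dots,q_N\in\{-1,1\}$ with $\sum_iq_i=\deg g$. Let $\mathcal{C}$ be the set of $N$-tuples $h=(h_1,\dots,h_N)$ of distinct points of $\Omega$. Let $\varrho(h)$ be the least of the numbers $|h_i-h_l|$, $i\neq l$, and $\dist(h_i,\partial\Omega)$. We write $\theta_z(x)=\arg(x-z)$, so that $\nabla\theta_z=(x-z)^\perp/|x-z|^2$, and we set
\[
m[h]=\pi\sum_iq_i\delta_{h_i},\qquad v[h]=\exp\ii\Big(\sum_iq_i\theta_{h_i}+H[h]\Big).
\]
The harmonic function $H[h]$ is chosen so that $v[h]=g$ on $\partial\Omega$. The current $\bj[h]=v[h]\times\nabla v[h]$ is solenoidal in $\Omega$. With $\Omega_r=\Omega\setminus\bigcup_i\overline{B_r(h_i)}$, the renormalized energy is
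\[
W(h)=\lim_{r\to0}\Big(\frac12\int_{\Omega_r}|\bj[h]|^2\dx-\pi N\log\frac1r\Big).
\]
We use the following facts from Bethuel, Brezis and H\'elein \cite[Chapters I, VIII]{BBH}. The function $W$ is smooth on $\mathcal{C}$. If all $q_i$ agree, then $W(h)\to\infty$ as $\varrho(h)\to0$. Finally, $\nabla W(h)=0$ if and only if $\bj[h]-q_i\nabla\theta_{h_i}$ vanishes at $h_i$ for every $i$. The symbol $\gamma_0$ denotes the core energy constant of \cite{BBH}.

\subsection{Main result}

\begin{Theorem}[{\bf Asymptotic limit}]\label{main}
Let $h^0\in\mathcal{C}$. Let $(\bu_\ep,d_\ep)_{\ep>0}$ be weak solutions in the sense of Section \ref{ws} whose initial data satisfy
\begin{gather*}
\bu_{0,\ep}\to\bu_0\ \mbox{weakly in}\ L^2,\qquad\|Jd_{0,\ep}-m[h^0]\|_\flat\to0,\\
\mathcal{E}_0=\limsup_{\ep\to0}\Big(\frac12\|\bu_{0,\ep}\|^2_{L^2}+E_\ep(d_{0,\ep})-N(\pi|\log\ep|+\gamma_0)\Big)<\infty.
\end{gather*}
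Then there are a subsequence, a time $T^*\in(0,\infty]$, a curve $h\in C([0,T^*);\mathcal{C})$ with $h(0)=h^0$, and functions $\bu$, $\psi$, such that the following holds for every $T<T^*$.
\begin{enumerate}
\item[(i)] {\bf Convergence.} We have $\psi\in L^\infty(0,T;W_0^{1,2})\cap L^2(0,T;W^{2,2})$ and
\begin{align*}
\bu_\ep&\to\bu&&\mbox{weakly in}\ L^2(0,T;W_0^{1,2})\ \mbox{and in}\ L^2((0,T)\times\Omega),\\
d_\ep&\to d=e^{\ii\psi}v[h]&&\mbox{in}\ C([0,T];L^2),\\
Jd_\ep(t)&\to m[h(t)]&&\mbox{in the flat norm, uniformly in}\ [0,T].
\end{align*}

\item[(ii)] {\bf Law of motion.} Each $h_i$ belongs to $W^{1,2}(0,T)$, and
\begin{equation}\label{law}
\lim_{r\to0}\frac1{r^2}\int_{B_r(h_i(t))}|\bu(t,x)-h_i'(t)|^2\dx=0\quad\mbox{for a.a.}\ t\in(0,T).
\end{equation}

\item[(iii)] {\bf Force balance.} For small $r>0$, the current $\bj=d\times\nabla d$ satisfies
\begin{equation}\label{bal}
\int_0^T\!\!\int_{B_r(h_i(t))}\frac{|\bj-q_i\nabla\theta_{h_i}|^2}{|x-h_i(t)|^2}\dx\dt<\infty.
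\end{equation}
The renormalized stress $\Sigma=\nabla d\odot\nabla d-\sum_i\nabla\theta_{h_i}\otimes\nabla\theta_{h_i}$ belongs to $L^2((0,T)\times\Omega)$.

\item[(iv)] {\bf Limit system.} We have $\Div\bu=0$ and
\begin{equation}\label{lim1}
\partial_td+\bu\cdot\nabla d-\ii\kappa(\curl\bu)\,d=\ii(\Delta\psi)\,d=\Delta d+|\nabla d|^2d\quad\mbox{a.e.}
\end{equation}
For all solenoidal $\bphi\in C_c^\infty([0,T)\times\Omega;\R^2)$,
\begin{multline}\label{lim2}
\int_0^T\!\!\int_\Omega\Big[\bu\cdot\partial_t\bphi+(\bu\otimes\bu-\nabla\bu+\Sigma):\nabla\bphi+\kappa\Delta\psi\curl\bphi\Big]\dx\dt\\
=-\int_\Omega\bu_0\cdot\bphi(0)\dx.
\end{multline}
For all $\tau\in[0,T]$,
\begin{equation}\label{lim3}
\frac12\|\bu(\tau)\|^2_{L^2}+\frac12\|\nabla\psi(\tau)\|^2_{L^2}+W(h(\tau))+\int_0^\tau\big(\|\nabla\bu\|^2_{L^2}+\|\Delta\psi\|^2_{L^2}\big)\dt\le\mathcal{E}_0.
\end{equation}
\end{enumerate}
If $T^*<\infty$, then $\liminf_{t\to T^*}\varrho(h(t))=0$. If all $q_i$ agree, then $T^*=\infty$.
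\end{Theorem}

In contrast to the case without fluid, the defects do move on the original time scale.

\begin{Corollary}\label{cor}
If all $q_i$ agree, then the distance from $h(t)$ to the set of critical points of $W$ tends to zero as $t\to\infty$.
\end{Corollary}

\begin{Remark}
The part of the stress removed in $\Sigma$ acts as a pressure, because
\begin{equation}\label{hess}
2\nabla\theta_0\otimes\nabla\theta_0=|x|^{-2}\,\mathbb{I}+\nabla^2\log|x|\quad\mbox{for}\ x\ne0.
\end{equation}
The bound \eqref{bal} says that the elastic (Peach--Koehler) force on each core vanishes.
\end{Remark}

\begin{Remark}
Admissible data exist for every $h^0\in\mathcal{C}$, for instance
\[
d_{0,\ep}=e^{\ii\psi_0}v[h^0]\prod_i\min\{1,|x-h_i^0|/\ep\},\qquad\psi_0\in C_c^\infty(\Omega).
\]
We do not prove uniqueness for the limit system, and we do not continue the solution past $T^*$.
\end{Remark}

\section{Uniform bounds}\label{u}

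We write $a\lesssim b$ if $a\le cb$ with $c$ independent of $\ep$ and of the scales $r$, $r_k$ used below.

\subsection{Bounds at a fixed time}

The next result is known, see Jerrard and Soner \cite{JS02}, Colliander and Jerrard \cite{CJ}, and Alicandro and Ponsiglione \cite{AP}.

\begin{Proposition}\label{GL}
\begin{enumerate}
\item[(a)] If $E_\ep(v_\ep)\le\pi N|\log\ep|+C$, then a subsequence of $Jv_\ep$ converges in the flat norm to $\pi\sum_lz_l\delta_{x_l}$, where $x_l\in\Omega$, $z_l\in\mathbb{Z}\setminus\{0\}$ and $\sum_l|z_l|\le N$.
\item[(b)] If $Jv_\ep\to\pm\pi\delta_z$ in the flat norm of $B_r(z)$, then
\[
\liminf_{\ep\to0}\big(E_\ep(v_\ep;B_r(z))-\pi\log(r/\ep)\big)\ge\gamma_0.
\]
\end{enumerate}
\end{Proposition}

We need the following standard consequence.

\begin{Lemma}\label{stat}
Let $|v_\ep|\le1$, $v_\ep=g$ on $\partial\Omega$, $E_\ep(v_\ep)\le\pi N|\log\ep|+C$, and $Jv_\ep\to m[h]$ with $h\in\mathcal{C}$. Then $\limsup_{\ep\to0}E_\ep(v_\ep;\Omega_r)<\infty$ for every $r>0$. Along a subsequence, $v_\ep\to e^{\ii\psi}v[h]$ in $L^2$ with $\psi\in W_0^{1,2}(\Omega)$, and
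\begin{equation}\label{u1}
\liminf_{\ep\to0}\big(E_\ep(v_\ep)-N(\pi|\log\ep|+\gamma_0)\big)\ge W(h)+\frac12\|\nabla\psi\|_{L^2}^2.
\end{equation}
\end{Lemma}

\begin{proof}
The first claim follows from Proposition \ref{GL}(b). Hence a subsequence converges, in $L^2(\Omega)$ and weakly in each $W^{1,2}(\Omega_r)$, to a map $v$ with $|v|=1$. Testing $Jv_\ep$ with a cut-off equal to one near $h_i$, we see that $v$ has degree $q_i$ around $h_i$. Thus $v=e^{\ii\psi}v[h]$, where $\psi\in W^{1,2}(\Omega_r)$ for all $r$ and $\psi=0$ on $\partial\Omega$.

By Proposition \ref{GL}(b), the left-hand side of \eqref{u1} is at least
\[
\frac12\int_{\Omega_r}|\bj[h]+\nabla\psi|^2\dx-\pi N\log\frac1r.
\]
The normal component of $\bj[h]$ on $\partial B_r(h_i)$ is bounded and has zero mean. Integration by parts and the trace inequality on $B_{2r}\setminus B_r$ give
\[
\Big|\int_{\Omega_r}\bj[h]\cdot\nabla\psi\dx\Big|\lesssim r\|\nabla\psi\|_{L^2(\Omega_r)}.
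\]
Letting $r\to0$, we get $\nabla\psi\in L^2(\Omega)$ and \eqref{u1}. Points have zero capacity, so $\psi\in W_0^{1,2}(\Omega)$.
\end{proof}

\subsection{Bounds along the flow}\label{track}

Put $K_n=\{b\in\mathcal{C}\mid\varrho(b)\ge2^{-n}\}$ and $\delta_n=2^{-n-3}$, for all $n\ge1$ such that $h^0\in K_n$. For small $\ep$, let $T_\ep^n$ be the largest $t\le n$ such that
\[
\dist_\flat\big(Jd_\ep(s),m[K_n]\big)\le\delta_n\quad\mbox{for all}\ s\le t.
\]

Let $t_\ep\le T_\ep^n$. By \eqref{m5} and Proposition \ref{GL}(a), a subsequence of $Jd_\ep(t_\ep)$ converges to an atomic measure within distance $\delta_n$ of some $m[b]$, $b\in K_n$. Test the difference with $(2^{-n-1}-|x-b_i|)_+$. Each of these $N$ disjoint discs must contain an atom. Hence it contains exactly one, of weight $\pi q_i$ and at distance at most $\delta_n$ from $b_i$. So the limit lies in $m[K_{n+1}]$, and Lemma \ref{stat} applies.

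As $t_\ep$ was arbitrary, \eqref{u1} and \eqref{m5} give, for small $\ep$,
\begin{equation}\label{u2}
\sup_{t\le T_\ep^n}\|\bu_\ep(t)\|_{L^2}^2+\int_0^{T_\ep^n}\big(\|\nabla\bu_\ep\|_{L^2}^2+\|f_\ep\|_{L^2}^2\big)\dt\le c(n).
\end{equation}
Since $|d_\ep|\le1$, equation \eqref{m3} then bounds $\partial_td_\ep$ in $L^2(0,T_\ep^n;W^{-1,2})$.

Suppose that $s_\ep,t_\ep\le T_\ep^n$ and $t_\ep-s_\ep\to0$. Along any subsequence given by Lemma \ref{stat}, the maps $d_\ep(s_\ep)$ and $d_\ep(t_\ep)$ have the same limit. This limit determines its singular points and their degrees, so the Jacobians have the same limit as well. The curves
\[
t\mapsto(d_\ep,Jd_\ep)(\min\{t,T_\ep^n\})
\]
are therefore asymptotically equicontinuous and asymptotically precompact for the norm $\|\cdot\|_{L^2}+\|\cdot\|_\flat$. By the Arzel\`a--Ascoli argument and a diagonal procedure, we may assume that they converge uniformly and that $T_\ep^n\to T^n$, for every $n$.

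The limit at time $T^n$ lies in $m[K_{n+1}]$, so equicontinuity gives $0<T^n<T^{n+1}$. Put $T^*=\lim_nT^n$. We obtain a curve $h\in C([0,T^*);\mathcal{C})$ and a phase $\psi(t)\in W_0^{1,2}$ for which $d_\ep$ and $Jd_\ep$ converge as in part (i) of Theorem \ref{main}. By \eqref{u1},
\begin{equation}\label{u3}
W(h(t))+\frac12\|\nabla\psi(t)\|_{L^2}^2\le\mathcal{E}_0\quad\mbox{for all}\ t<T^*.
\end{equation}
If $T^*<n$, then $m[h(T^n)]$ is at distance $\delta_n$ from $m[K_n]$, whence $\varrho(h(T^n))<2^{-n}$. Together with \eqref{u3}, this proves both assertions on $T^*$.

From now on, $T<T^*$ is fixed. Let $\mathcal{K}\subset[0,T]\times\Omega$ be a compact set disjoint from the trajectories, with time slices $\mathcal{K}_t$. Lemma \ref{stat}, applied at arbitrary times $t_\ep\to t$, yields
\begin{equation}\label{u4}
\limsup_{\ep\to0}\ \sup_{t\le T}E_\ep(d_\ep(t);\mathcal{K}_t)<\infty.
\end{equation}

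\subsection{Compactness away from the defects}

\begin{Lemma}\label{strong}
For every $\mathcal{K}$ as above, $\nabla d_\ep\to\nabla d$ in $L^2(\mathcal{K})$.
\end{Lemma}

\begin{proof}
By \eqref{u2}, the set of times where $\|f_\ep(t)\|_{L^2}>M$ has measure $O(M^{-2})$. In view of \eqref{u4} and dominated convergence, it suffices to prove the following claim at a fixed time. If $E_\ep(d_\ep;B)$ and $\|f_\ep\|_{L^2(B)}$ are bounded on a disc $B$ and $d_\ep\to d$ in $L^2$, then $\nabla d_\ep\to\nabla d$ in $L^2_{\rm loc}(B)$.

We follow the classical argument of \cite{BBH,St}. Let $x_0$ range over a compact subset of $B$. Choose $s\in(\ep^{1/2},\ep^{1/4})$ such that $s$ times the integral of the energy density over $\partial B_s(x_0)$ is $O(|\log\ep|^{-1})$. Multiplying the definition of $f_\ep$ by $(x-x_0)\cdot\nabla d_\ep$ gives
\[
\ep^{-2}\int_{B_s(x_0)}(1-|d_\ep|^2)^2\dx\lesssim|\log\ep|^{-1}+s.
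\]
By elliptic regularity, the maps $y\mapsto d_\ep(x_0+\ep y)$ are bounded in $W^{2,2}(B_1)$, hence equicontinuous. It follows that $|d_\ep|\to1$ locally uniformly.

On a smaller disc we may write $d_\ep=\rho_\ep e^{\ii\vartheta_\ep}$, with $\vartheta_\ep\to\vartheta$ weakly in $W^{1,2}$ and
\[
\Div(\rho_\ep^2\nabla\vartheta_\ep)=d_\ep\times f_\ep,\qquad
\Delta\rho_\ep-\rho_\ep|\nabla\vartheta_\ep|^2+\frac{\rho_\ep(1-\rho_\ep^2)}{\ep^2}=\frac{f_\ep\cdot d_\ep}{\rho_\ep}.
\]
Let $\chi\ge0$ be a cut-off. Testing the first equation with $\chi(\vartheta_\ep-\vartheta)$ gives $\nabla\vartheta_\ep\to\nabla\vartheta$ in $L^2_{\rm loc}$. Testing the second with $\chi(1-\rho_\ep)\ge0$ gives $\int\chi|\nabla\rho_\ep|^2\lesssim\sup\big[(1-\rho_\ep)1_{{\rm supp}\,\chi}\big]\to0$.
\end{proof}

\section{Restriction operator}\label{r}

\subsection{Restriction of solenoidal functions}

In the plane and for smooth functions, an operator of the type introduced in \cite{FRZ} can be written explicitly. Fix $\chi_0\in C_c^\infty(B_2)$ with $\chi_0=1$ on $B_1$. For a smooth field $\bphi=\nabla^\perp\Psi$, set
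\[
\mathbf{R}_r(z)[\bphi]=\bphi-\nabla^\perp\Big[\chi_0\Big(\frac{x-z}r\Big)\big(\Psi(x)-\Psi(z)-\nabla\Psi(z)\cdot(x-z)\big)\Big].
\]
This field is smooth and solenoidal. It equals $\bphi(z)$ on $B_r(z)$ and $\bphi$ outside $B_{2r}(z)$. By Taylor's formula, for $r\le1$,
\begin{equation}\label{r1}
r^{-1}\big|\mathbf{R}_r(z)[\bphi]-\bphi\big|+\big|\nabla_x(\mathbf{R}_r(z)[\bphi]-\bphi)\big|+\big|\nabla_z\mathbf{R}_r(z)[\bphi]\big|\lesssim\|\bphi\|_{C^1}1_{B_{2r}(z)}.
\end{equation}
For $b\in\mathcal{C}$ and $4r<\varrho(b)$, we denote by $\mathbf{R}_r(b)$ the composition of the operators $\mathbf{R}_r(b_i)$. They act on disjoint discs.

\subsection{Test functions for the mean velocity}

Fix a radial function $\eta\in C_c^\infty(B_1)$ which is a positive constant on $B_{1/2}$ and satisfies $\int\eta=1$. Put $\eta_r=r^{-2}\eta(\cdot/r)$.

\begin{Lemma}\label{mean}
For $0<r\le r_0$ and a unit vector $\be$, the field
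\[
\Phi_r^{\be}=(\eta_r-\eta_{r_0})\be-\nabla(\be\cdot\nabla)\Delta^{-1}(\eta_r-\eta_{r_0})
\]
is smooth, solenoidal, and supported in $\overline{B_{r_0}}$. Moreover,
\[
\Phi_r^{\be}=\tfrac12\eta(0)(r^{-2}-r_0^{-2})\be\ \ \mbox{on}\ B_{r/2},\qquad|\nabla\Phi_r^{\be}(x)|\lesssim|x|^{-3},
\]
and $\int\mathbf{v}\cdot\Phi_r^{\be}\dx=\be\cdot\int(\eta_r-\eta_{r_0})\mathbf{v}\dx$ for every solenoidal $\mathbf{v}$.
\end{Lemma}

\begin{proof}
We have $\nabla\Delta^{-1}\eta_r=\frac{x}{2\pi|x|^2}\int_{B_{|x|}}\eta_r$. This equals $\eta(0)x/(2r^2)$ for $|x|\le r/2$ and $x/(2\pi|x|^2)$ for $|x|\ge r$. In particular, $\nabla\Delta^{-1}(\eta_r-\eta_{r_0})$ has compact support. All claims follow.
\end{proof}

\subsection{The elastic force}

\begin{Lemma}\label{PK}
Let $\Phi\in C_c^\infty(\R^2;\R^2)$ be solenoidal and constant near $z$. Let $G\in\R^2$, $q=\pm1$, and $\bj_0=q\nabla\theta_z+G$. Then
\[
\int\bj_0\otimes\bj_0:\nabla\Phi\dx=-2\pi q\,G^\perp\cdot\Phi(z).
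\]
\end{Lemma}

\begin{proof}
The term $G\otimes G$ contributes zero. So does $\nabla\theta_z\otimes\nabla\theta_z$, by \eqref{hess} and $\Div\Phi=0$. One of the two mixed terms is $q\int\nabla\theta_z\cdot\nabla(G\cdot\Phi)=0$. With $\Phi=\nabla^\perp\Psi$, the other is
\[
q\int\nabla^\perp\log|x-z|\cdot\nabla^\perp(G\cdot\nabla\Psi)\dx=-2\pi q\,G\cdot\nabla\Psi(z)=-2\pi q\,G^\perp\cdot\Phi(z).\qedhere
\]
\end{proof}

\section{Convergence: Proof of Theorem \ref{main}}\label{c}

By \eqref{u2} and a further diagonal extraction, we may assume that $\bu_\ep\to\bu$ weakly in $L^2(0,T;W_0^{1,2})$ and $f_\ep\to f$ weakly in $L^2((0,T)\times\Omega)$ for each $T<T^*$. Also $\bu\in L^\infty(0,T;L^2)$, so $\bu\in L^4((0,T)\times\Omega)$ by Ladyzhenskaya's inequality.

\subsection{Limit in the director equation}

The maps $d_\ep$ are bounded and converge strongly. Writing the transport term in divergence form, we may pass to the limit in \eqref{m3}. We have $\bj=\bj[h]+\nabla\psi$ and $|\nabla d|=|\bj|$, so \eqref{u3} gives $\nabla d\in L^\infty(0,T;L^p)$ for $p<2$. Hence $\partial_td\in L^2(0,T;L^p)$ for $p<2$, and
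\[
\partial_td+\bu\cdot\nabla d-\ii\kappa(\curl\bu)\,d=f\quad\mbox{a.e.}
\]
As $|d|=1$, the left-hand side is orthogonal to $d$. Therefore $f=\ii(d\times f)d$.

Next, we let $\ep\to0$ in the identity $\Div(d_\ep\times\nabla d_\ep)=d_\ep\times f_\ep$, away from the trajectories. This gives $\Delta\psi=d\times f$ there. Points are removable for $W^{1,2}$ solutions, so the equation holds in $\Omega$ for a.a. $t$. Thus $\psi\in L^2(0,T;W^{2,2})$ and \eqref{lim1} holds. Moreover, $\nabla\psi\in L^4((0,T)\times\Omega)$.

\subsection{Limit in the momentum equation}\label{mom}

Let $\bphi\in C_c^\infty(\Omega;\R^2)$ be solenoidal and let $t_0\in[0,T]$. For small $r$, put $\bphi_r=\mathbf{R}_r(h(t_0))[\bphi]$. On a time interval around $t_0$, the support of $\nabla\bphi_r$ stays away from the defects. By \eqref{m4}, \eqref{u2} and \eqref{u4}, the functions $t\mapsto\int\bu_\ep\cdot\bphi_r\dx$ are bounded in $W^{1,2}$ on that interval.

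Since $\|\bphi_r-\bphi\|_{L^2}\lesssim r^2$, the functions $t\mapsto\int\bu_\ep\cdot\bphi\dx$ are equicontinuous. Hence $\bu_\ep\to\bu$ in $C_{\rm weak}([0,T];L^2)$. Combined with the bound in $L^2(0,T;W_0^{1,2})$, this gives strong convergence in $L^2((0,T)\times\Omega)$. Part (i) is proved, and \eqref{lim3} follows from \eqref{m5}, \eqref{u1} and weak lower semicontinuity.

We call a solenoidal field $\bphi\in C_c^\infty([0,T)\times\Omega;\R^2)$ \emph{admissible} if $\nabla\bphi$ vanishes in a neighbourhood of the trajectories. For such fields, Lemma \ref{strong} allows us to pass to the limit in \eqref{m4}:
\begin{multline}\label{c1}
\int_0^T\!\!\int_\Omega\Big[\bu\cdot\partial_t\bphi+(\bu\otimes\bu-\nabla\bu+\bj\otimes\bj):\nabla\bphi+\kappa\Delta\psi\curl\bphi\Big]\dx\dt\\
=-\int_\Omega\bu_0\cdot\bphi(0)\dx.
\end{multline}

\subsection{Motion of the defects}

\subsubsection{H\"older continuity}

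For two times $s,t$ we have
\[
\bj(t)-\bj(s)=(d(t)-d(s))\times\nabla(d(t)+d(s))-\nabla(d(t)\times d(s)),
\]
and $\curl\bj=2m[h]$. Let $\chi$ be Lipschitz and supported in the closure of a disc $B\subset\Omega$ of radius $r$. Since $\|\nabla d\|_{L^{4/3}(B)}\lesssim r^{1/2}$ and $|d|=1$, H\"older's inequality gives
\begin{equation}\label{c2}
\big|\langle m[h(t)]-m[h(s)],\chi\rangle\big|\lesssim r^{1/2}\|\nabla\chi\|_{L^\infty}\|d(t)-d(s)\|_{L^1(B)}^{1/4}.
\end{equation}
By \eqref{lim1} and the $L^4$ bound on $\bu$,
\[
\|d(t)-d(s)\|_{L^1(B)}\lesssim r|t-s|^{1/2}+r^{1/2}|t-s|^{3/4}.
\]

Take $\chi=(1-|x-h_i(s)|/r)_+$, with $r$ small and $|t-s|\le cr^2$. By uniform continuity of $h$, no other defect enters the support of $\chi$. If $c$ is small enough, \eqref{c2} gives $\chi(h_i(t))>0$, that is, $|h_i(t)-h_i(s)|<r$. Thus $h\in C^{1/2}[0,T]$.

\subsubsection{Dyadic scales}

We now fix one defect and write $h$, $q$ for $h_i$, $q_i$. Choose $r_0\le\sqrt T$ such that $B_{8r_0}(h(t))$ lies in $\Omega$ and contains no other defect, for all $t\le T$. In $B_{4r_0}(h(t))$,
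\[
\bj=q\nabla\theta_h+\nabla\Theta,
\]
where $\Theta-\psi$ is harmonic with bounded derivatives. In particular, $\Delta\Theta=\Delta\psi$. For $k\ge0$ put
\begin{gather*}
r_k=2^{-k}r_0,\qquad A_k(t)=\{r_k/4<|x-h(t)|<4r_k\},\\
\Lambda_k(t)=r_k+\sum_{l\ge0}2^{-|k-l|/4}\big(\|\nabla\bu\|_{L^2(A_l(t))}+\|\nabla^2\Theta\|_{L^2(A_l(t))}\big).
\end{gather*}
The annuli have bounded overlap, so Young's inequality for convolutions gives
\begin{equation}\label{c3}
\sum_{k\ge0}\|\Lambda_k\|^2_{L^2(0,T)}<\infty.
\end{equation}
Note that $\Lambda_k$ and $\Lambda_{k+1}$ are comparable. Below, $O(\Lambda_k)$ denotes a function of time bounded a.e. by $c\Lambda_k(t)$, with $c$ independent of $k$ and $t$.

Let $U_k(t)$ and $G_k(t)$ be the mean values of $\bu$ and $\nabla\Theta$ over $A_k(t)$. The energy bound gives $|U_k|+|G_k|\lesssim r_k^{-1}$. Poincar\'e's inequality, applied along a chain of overlapping annuli, gives
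\begin{equation}\label{c4}
\|\bu-U_k\|_{L^2(A_l)}+\|\nabla\Theta-G_k\|_{L^2(A_l)}\lesssim r_l\,2^{|k-l|/4}\Lambda_k\quad\mbox{for all}\ k,l\ge0.
\end{equation}
In particular,
\begin{equation}\label{c5}
|U_{k+1}-U_k|+|G_{k+1}-G_k|+r_k^{-1}\|\bu-U_k\|_{L^2(B_{4r_k}(h))}\lesssim\Lambda_k.
\end{equation}
Finally, mollifying $h\in C^{1/2}$ over times of order $r_k^2$, we obtain smooth curves $b_k$ with
\begin{equation}\label{c6}
|b_k-h|\le r_k/8,\qquad|b_k'|\lesssim r_k^{-1}.
\end{equation}

\subsubsection{The director equation on the scale $r_k$}

Take $0\le\chi\in C_c^\infty(1/2,1)$ with $\pi\int\chi(s)s^{-1}\,\mathrm{d}s=1$, and set
\[
\mathbf{w}_k(y)=\chi(|y|/r_k)\nabla\theta_0(y),\qquad X_k(t)=q\int\Theta(t,b_k(t)+y)\,\mathbf{w}_k(y)\dy.
\]
The components of $\mathbf{w}_k$ are of size $r_k^{-1}$ and contain only the first angular harmonic. In particular, they have zero mean.

\begin{Lemma}\label{LP}
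With $c_1=\pi\int\chi(s)s\,\mathrm{d}s>0$, we have
\begin{equation}\label{P}
(h-X_k)'=U_k+O(\Lambda_k),\qquad r_k^{-2}X_k=c_1q\,G_k^\perp+O(\Lambda_k),
\end{equation}
the derivative being understood in $\mathcal{D}'(0,T)$.
\end{Lemma}

\begin{proof}
Let $A=\{r_k/2<|y|<r_k\}$, so that $b_k+A\subset A_k$. For $|z|\le r_k/8$, the function
\[
\beta_z(y)=\theta_z(y)-\theta_0(y)=\operatorname{Im}\log(1-z/y)
\]
is single valued in $A$. The first term of its power series is $-z\cdot\nabla\theta_0(y)$. All other terms of $\beta_z$, and all terms of $\nabla\beta_z$, are angular harmonics of order at least two. Therefore
\begin{equation}\label{c7}
\int\beta_z\mathbf{w}_k\dy=-z,\qquad\int(\be\cdot\nabla\theta_z)\mathbf{w}_k\dy=\be\quad\mbox{for all}\ \be\in\R^2.
\end{equation}

The map $v(t,y)=d(t,b_k(t)+y)e^{-\ii q\theta_0(y)}$ belongs to $W^{1,2}((0,T)\times A;\mathbb{S}^1)$, by \eqref{lim1} and the $L^4$ bounds on $\bu$ and $\nabla\psi$. Hence
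\[
\partial_t(v\times\nabla v)-\nabla(v\times\partial_tv)=2\,\partial_tv\times\nabla v=0.
\]
Here, with $\bu$, $\bj$, $\psi$, $\Theta$ evaluated at $b_k+y$,
\[
v\times\nabla v=\nabla(\Theta+q\beta_{h-b_k}),\qquad v\times\partial_tv=(b_k'-\bu)\cdot\bj+\Delta\psi+\kappa\curl\bu.
\]
Each component of $\mathbf{w}_k$ is the divergence of a field in $C_c^\infty(A;\R^2)$. Testing with these fields and using \eqref{c7}, we get
\begin{equation}\label{c8}
(X_k-h+b_k)'=q\int\big[(b_k'-\bu)\cdot\bj+\Delta\psi+\kappa\curl\bu\big]\mathbf{w}_k\dy.
\end{equation}

The last two terms in the bracket contribute $O(\Lambda_k)$. By \eqref{c7} and \eqref{c4}, the part $q\nabla\theta_h$ of $\bj$ contributes $b_k'-U_k+O(\Lambda_k)$. For the remaining part, write
\[
(b_k'-\bu)\cdot\nabla\Theta=(b_k'-\bu)\cdot(\nabla\Theta-G_k)+(U_k-\bu)\cdot G_k+(b_k'-U_k)\cdot G_k.
\]
The third term is constant in $y$ and drops out. The first two contribute $O(\Lambda_k)$, by \eqref{c4} and the bound $\|b_k'-\bu\|_{L^2(A_k)}+r_k|G_k|\lesssim1$. This proves the first relation in \eqref{P}.

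Up to a constant, $\Theta(b_k+y)$ differs from $G_k\cdot y$ by $O(r_k^2\Lambda_k)$ in $L^2(A)$. Since $\|\mathbf{w}_k\|_{L^2}\lesssim1$ and $\int(G_k\cdot y)\mathbf{w}_k\dy=c_1r_k^2G_k^\perp$, the second relation follows.
\end{proof}

\subsubsection{The momentum equation on the scale $r_k$}

Set
\[
D_k(t)=\int(\eta_{r_k}-\eta_{r_0})(x-b_k(t))\,\bu\dx,\qquad V(t)=\int\eta_{r_0}(x-h(t))\,\bu\dx.
\]
The function $V$ is bounded and does not depend on $k$.

\begin{Lemma}\label{LM}
With $c_2=\pi\eta(0)>0$, we have
\begin{equation}\label{M}
r_k^2D_k'=-c_2q\,G_k^\perp+O(\Lambda_k),\qquad D_k=U_k-V+O(\Lambda_k).
\end{equation}
\end{Lemma}

\begin{proof}
The second relation follows from \eqref{c5}, \eqref{c6} and $r_k\le\Lambda_k$.

Let $\Phi(t,x)=\Phi^{\be}_{r_k}(x-b_k(t))$ be the shifted field from Lemma \ref{mean}. By \eqref{c6}, the field $\zeta(t)\Phi$ is admissible for all $\zeta\in C_c^\infty(0,T)$. We have $\partial_t\Phi=-(b_k'\cdot\nabla)\Phi$ and $\int((\bu-b_k')\cdot\nabla)\Phi\dx=0$. Thus \eqref{c1} yields
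\[
\be\cdot D_k'=\int\Big[(\bu-U_k)\cdot((\bu-b_k')\cdot\nabla)\Phi-\nabla\bu:\nabla\Phi+\kappa\Delta\psi\curl\Phi+\bj\otimes\bj:\nabla\Phi\Big]\dx.
\]

The gradient $\nabla\Phi$ is supported in $\bigcup_{l\le k}A_l$, and $|\nabla\Phi|\lesssim r_l^{-3}$ on $A_l$ for $l\le k$. Put $\bj_k=q\nabla\theta_h+G_k$, so that $\bj-\bj_k=\nabla\Theta-G_k$. For $l\le k$,
\[
\|\bu-b_k'\|_{L^2(A_l)}+\|\bj\|_{L^2(A_l)}+\|\bj_k\|_{L^2(A_l)}\lesssim2^{k-l}.
\]
Using \eqref{c4} and the definition of $\Lambda_k$, we obtain
\[
\Big|\be\cdot D_k'-\int\bj_k\otimes\bj_k:\nabla\Phi\dx\Big|\lesssim\sum_{l\le k}r_l^{-3}\,2^{k-l}\,r_l\,2^{(k-l)/4}\Lambda_k\lesssim r_k^{-2}\Lambda_k.
\]
By Lemmas \ref{mean} and \ref{PK}, the integral on the left equals $-c_2q(r_k^{-2}-r_0^{-2})G_k^\perp\cdot\be$. As $r_k^2|G_k|\lesssim r_k\le\Lambda_k$, the first relation follows.
\end{proof}

\subsubsection{Force balance}

We compare two consecutive scales. Put $Z_k=r_k^{-2}(X_k-X_{k+1})$ and $Y_k=D_k-D_{k+1}$. The unknown speed $h'$ cancels, and \eqref{P}, \eqref{M}, \eqref{c5} give
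\begin{align*}
Z_k&=\tfrac34c_1q\,G_k^\perp+O(\Lambda_k),&r_k^2Z_k'&=O(\Lambda_k),\\
r_k^2Y_k'&=3c_2q\,G_k^\perp+O(\Lambda_k),&Y_k&=O(\Lambda_k).
\end{align*}
In particular, $Z_k=\frac{c_1}{4c_2}r_k^2Y_k'+O(\Lambda_k)$.

Divide $(0,T)$ into intervals $I$ of length between $r_k^2$ and $2r_k^2$. Integrate the last identity against a bump function in $C_c^\infty(I)$ with integral one, and move the derivative from $Y_k$ to the bump. The resulting mean of $Z_k$ is bounded by a multiple of $|I|^{-1}\int_I\Lambda_k\dt$. So is the oscillation of $Z_k$ on $I$, because $r_k^2Z_k'=O(\Lambda_k)$. Hence $\|Z_k\|_{L^2(0,T)}\lesssim\|\Lambda_k\|_{L^2(0,T)}$, and consequently
\begin{equation}\label{c9}
\|G_k\|_{L^2(0,T)}\lesssim\|\Lambda_k\|_{L^2(0,T)}.
\end{equation}

By \eqref{c4},
\[
\int_{B_{r_0}(h)}\frac{|\nabla\Theta|^2}{|x-h|^2}\dx\lesssim\sum_{k\ge0}\big(|G_k|^2+\Lambda_k^2\big),
\]
so \eqref{bal} follows from \eqref{c3} and \eqref{c9}. Near the defect,
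\[
\bj\otimes\bj-\nabla\theta_h\otimes\nabla\theta_h=q(\nabla\theta_h\otimes\nabla\Theta+\nabla\Theta\otimes\nabla\theta_h)+\nabla\Theta\otimes\nabla\Theta.
\]
Together with $\nabla\psi\in L^4$, this gives $\Sigma\in L^2((0,T)\times\Omega)$. Part (iii) is proved.

\subsubsection{Velocity of the defect}

In this paragraph, $\|\cdot\|$ is the norm of $L^2(0,T)$ and $\tau_k=r_k^2$. Put $\widetilde h(t)=h(t)-\int_0^tV\,\mathrm{d}s$. By \eqref{P}, \eqref{M} and \eqref{c9},
\[
(\widetilde h-X_k)'=D_k+n_k,\qquad\|n_k\|+\tau_k^{-1}\|X_k\|+\tau_k\|D_k'\|\lesssim\|\Lambda_k\|.
\]
Let $\mu_k$ solve $\mu_k'+\mu_k/\tau_k=n_k$, $\mu_k(0)=0$. Then $\|\mu_k\|\le\tau_k\|n_k\|$ and $\|\mu_k'\|\le2\|n_k\|$. The function $\alpha_k=\widetilde h-X_k-\mu_k$ satisfies $\alpha_k'=D_k+\mu_k/\tau_k$. Therefore
\begin{equation}\label{c10}
\tau_k^{-1}\|\widetilde h-\alpha_k\|+\|\alpha_k'-D_k\|+\tau_k\|\alpha_k''\|\lesssim\|\Lambda_k\|.
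\end{equation}

Let $K$ be the $K$-functional of the pair $(L^2(0,T),W^{2,2}(0,T))$. The norms $\|\alpha_k\|$ are bounded, so \eqref{c10} gives
\[
\tau_k^{-1}K(\tau_k^2,\widetilde h)\le\tau_k^{-1}\|\widetilde h-\alpha_k\|+\tau_k\|\alpha_k\|_{W^{2,2}(0,T)}\lesssim\|\Lambda_k\|.
\]
By \eqref{c3}, this sequence is square summable. This means that $\widetilde h\in(L^2,W^{2,2})_{1/2,2}=W^{1,2}(0,T)$, see \cite{LM}. Hence $h\in W^{1,2}(0,T)$.

To identify $h'$, take $0\le\zeta\in C_c^\infty(0,1)$ with $\int\zeta=1$, and put $S_kw(t)=\int w(t+\tau_ks)\zeta(s)\,\mathrm{d}s$. Let $T'<T$. For large $k$, \eqref{c10} gives
\[
\|D_k-S_k\widetilde h'\|_{L^2(0,T')}\lesssim\|D_k-\alpha_k'\|+\tau_k\|\alpha_k''\|+\tau_k^{-1}\|\alpha_k-\widetilde h\|\lesssim\|\Lambda_k\|.
\]
By \eqref{c3}, both $D_k-S_k\widetilde h'$ and $\Lambda_k$ tend to zero a.e. By Lebesgue's differentiation theorem, $S_k\widetilde h'\to h'-V$ a.e. The second relation in \eqref{M} now shows that $U_k\to h'$ a.e. Finally, \eqref{c5} gives
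\[
r_k^{-2}\int_{B_{4r_k}(h)}|\bu-h'|^2\dx\lesssim|U_k-h'|^2+\Lambda_k^2\to0\quad\mbox{for a.a.}\ t.
\]
This is \eqref{law}, and part (ii) is proved.

\subsection{General test functions}

We again write $h=(h_1,\dots,h_N)$. We choose $r_0$ common to all defects and collect the curves \eqref{c6} into $b_k(t)\in\mathcal{C}$. By Lemma \ref{PK} with $G=0$, we may replace $\bj\otimes\bj$ by $\Sigma$ in \eqref{c1}. So \eqref{lim2} holds for admissible fields.

Let $\bphi$ be any solenoidal test function. For large $k$, the field $\bphi_k=\mathbf{R}_{r_k}(b_k(t))[\bphi]$ is admissible. It coincides with $\bphi$ outside the set $\mathcal{B}_k(t)=\bigcup_iB_{3r_k}(h_i(t))$. By \eqref{r1} and \eqref{c6},
\[
|\bphi_k-\bphi|\lesssim r_k,\qquad|\nabla(\bphi_k-\bphi)|\lesssim1,\qquad|\partial_t(\bphi_k-\bphi)|\lesssim r_k^{-1}.
\]
The error in the term with the time derivative is thus at most a multiple of $\int_0^T\|\bu\|_{L^2(\mathcal{B}_k(t))}\dt$, which tends to zero. The other errors vanish because $\bu\otimes\bu$, $\nabla\bu$, $\Sigma$, $\Delta\psi$ and $\bu_0$ are integrable. Hence \eqref{lim2} holds for $\bphi$, and the proof of Theorem \ref{main} is complete. \qed

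\subsection{Large time: Proof of Corollary \ref{cor}}

By \eqref{lim3}, the curve $h$ stays in a compact subset of $\mathcal{C}$, the norm $\|\nabla\psi\|_{L^2}$ is bounded, and the total dissipation is finite. Suppose that $t_n\to\infty$ and $h(t_n)\to b$. We have to show that $\nabla W(b)=0$.

Shift time by $t_n$. Then $\bu\to0$ in $L^2(0,1;W^{1,2})$ and $\psi\to0$ in $L^2(0,1;W^{2,2})$. By \eqref{lim1}, $\partial_td\to0$ in $L^1((0,1)\times\Omega)$. Hence \eqref{c2} and the continuity of $h$ give $h(t_n+\cdot)\to b$ uniformly on $[0,1]$.

Let $\Phi\in C_c^\infty(B_1;\R^2)$ be solenoidal and equal to $\be$ near the origin, and put $\Phi_r=\Phi((\cdot-b_i)/r)$ with $r$ small. Let $\zeta\in C_c^\infty(0,1)$ have integral one. The field $\zeta(t-t_n)\Phi_r$ is admissible for large $n$. Using it in \eqref{c1} and letting $n\to\infty$, we obtain
\[
\int\bj[b]\otimes\bj[b]:\nabla\Phi_r\dx=0.
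\]
Near $b_i$, we have $\bj[b]=q_i\nabla\theta_{b_i}+G+O(|x-b_i|)$ for some $G\in\R^2$. Lemma \ref{PK} gives $G^\perp\cdot\be=O(r)$. As $r$ and $\be$ are arbitrary, $G=0$. This holds for each $i$, so $\nabla W(b)=0$. \qed

\end{document}
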